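\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fh}{\mathfrak h}
\newcommand{\pl}{\preccurlyeq}
\newcommand{\sh}{\mathsf s}
\newcommand{\rB}{\widetilde B}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Polynomial isoperimetric inequalities for minimax groups and Lie groups}
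\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n$, we determine which finitely generated, virtually solvable minimax groups and which connected Lie groups satisfy polynomial isoperimetric inequalities for integral chains in all dimensions up to $n$. The criterion is a convexity condition on the weights that occur in the homology of certain nilpotent Lie algebras, one for each place of $\Q$. In the first dimension where it fails, the filling function grows at least as fast as $\exp(m^\epsilon)$. This extends to all dimensions the homological form of the dichotomy proved by Cornulier and Tessera for Dehn functions. From dimension three onward, a new kind of obstruction appears.
\end{abstract}

\tableofcontents

\section{Introduction}

A group is \emph{virtually solvable minimax} if it has a finite subnormal series whose factors are finite, infinite cyclic, or quasicyclic. The finitely generated groups of this kind include the polycyclic groups and all finitely generated solvable matrix groups over $\Q$. P.~Kropholler and K.~Lorensen \cite{KL} showed that each of them is a quotient of a virtually torsion-free one. Together with \cite{PSC}, this implies that all those of exponential growth have the same return probability, $\exp(-m^{1/3})$. That invariant therefore cannot tell these groups apart. Our subject is a finer family of isoperimetric invariants, namely the cost of filling cycles of a given dimension. We treat connected Lie groups at the same time.

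Let $G$ be a compactly generated, locally compact group with a word metric. Let $C(G)$ be the chain complex whose $q$-simplices are the elements of $G^{q+1}$, and let $C^d(G)$ be spanned by the simplices of diameter at most $d$. The \emph{mass} of an integral chain is its $\ell^1$-norm. Consider the reduced $(n-1)$-cycles in $C^d(G)$ whose mass and diameter are at most $m$. We write $\FV^n_{d,d'}(m)$ for the supremum, over these cycles, of the least mass of a filling in $C^{d'}(G)$; the value $\infty$ is allowed.

\begin{definition}
The group $G$ has \emph{property $\mathrm P_n$} if, for each $d$, there is a $d'$ such that $\FV^i_{d,d'}$ is polynomially bounded for all $i\le n$.
\end{definition}

This property is a quasi-isometry invariant. For a discrete group, it says that $G$ has type $\mathrm{FP}_n$ and that its homological Dehn functions $\FV^2,\dots,\FV^n$ are polynomially bounded. For a connected Lie group, it expresses the same bounds for integral Lipschitz cycles in the quotient by a maximal compact subgroup.

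\begin{question}
Which minimax groups, and which connected Lie groups, have property $\mathrm P_n$?
\end{question}

\begin{question}
How large is the first filling function that is not polynomially bounded?
\end{question}

\subsection{Weights}\label{weights}

We attach to $G$ a real vector space $V$ and nilpotent Lie algebras $\fh_v$ over the completions $\Q_v$ of $\Q$, where $\Q_\infty=\R$.

Suppose first that $G$ is a finitely generated, virtually solvable minimax group. By \cite[Theorem 1.5]{KL}, $G$ is the quotient of a finitely generated, virtually torsion-free, virtually solvable minimax group by a subgroup of its Fitting subgroup. After passing to finite index, we may thus write $G=G^*/M$, where $G^*$ is torsion-free and $M$ lies in a nilpotent normal subgroup $H^*$ with $G^*/H^*$ free abelian. Put $V=(G^*/H^*)\otimes\R$. Let $M_\infty$ be the real Mal'cev completion of $M$, and let $M_p$ be the closure of $M$ in its $p$-adic Mal'cev completion. We define $\fh_v$ to be the Lie algebra of the $\Q_v$-completion of $H^*$, modulo the largest $\Q_v$-subspace of $\log M_v$. If $G$ is torsion-free, we can take $M=1$.

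If $G$ is a connected Lie group, we replace it by a quasi-isometric real triangulable group, that is, a closed connected group of real triangular matrices (see \cite[\S1.3]{CT}). We then take $V=G/[G,G]$, let $\fh_\infty$ be the Lie algebra of $[G,G]$, and put $\fh_p=0$.

In either case, $\fh_v$ is graded by $V^*$, an element having \emph{weight} $\gamma$ when the corresponding eigenvalues of $x\in V$ have absolute value $e^{\gamma(x)}$ (see \S\ref{env}). Let $\fn_v$ be the subalgebra generated by the elements of nonzero weight. It vanishes for almost all $v$; for a triangulable group, $\fn_\infty$ is the exponential radical. The Lie algebra homology $H_j(\fn_v)$, taken over $\Q_v$, inherits the grading. For $j,n\geq1$, set
\[
W_j=\{\beta\in V^* : H_j(\fn_v)_\beta\neq0\text{ for some }v\}
\]
and
\[
\Delta_n=\bigcup_{j=1}^n\ \ \bigcup_{\beta\in W_j,\ \alpha_1,\dots,\alpha_{n-j}\in W_1}
\operatorname{conv}\{\beta,\alpha_1,\dots,\alpha_{n-j}\}.
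\]

\subsection{The criterion}

Our main result answers both questions.

\begin{theorem}\label{main}
Let $G$ be a finitely generated, virtually solvable minimax group or a connected Lie group.
\begin{enumerate}[{\rm (i)}]
\item $G$ has property $\mathrm P_n$ if and only if $0\notin\Delta_n$.
\item Let $n$ be the least integer with $0\in\Delta_n$. Then there is a $d$ such that, for every $d'$, we have $\FV^n_{d,d'}(m)\geq\exp(m^\epsilon)$ for some $\epsilon>0$ and all large $m$.
\end{enumerate}
\end{theorem}

The least such $n$ can be found by linear algebra, and the theorem shows that it is a quasi-isometry invariant. The following special case deserves separate mention.

\begin{corollary}
For a virtually polycyclic group or a connected Lie group, either all the functions $\FV^n$ are polynomially bounded, or the first one that is not grows at least as fast as $\exp(m^\epsilon)$ for some $\epsilon>0$. \hfill$\square$
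\end{corollary}

We do not determine the degrees of the polynomials or the best value of $\epsilon$. Nor do we decide when the function in (ii) is finite for a non-polycyclic minimax group.

\subsection{Earlier work}

For $n=2$, the condition $0\in\Delta_2$ says that either two weights in $W_1$ point in opposite directions or $0\in W_2$. These two obstructions were found by H.~Abels \cite{Abels} in his solution of the compact presentability problem for $p$-adic groups. Y.~Cornulier and R.~Tessera \cite{CT} proved that they also decide whether the Dehn function is polynomial or exponential, for connected Lie groups and for standard solvable groups over local fields. Their theorem is the closest predecessor of ours. It concerns discs rather than chains, so in dimension two it is the stronger statement.

The problem in higher dimensions goes back to M.~Gromov \cite[\S5]{Gromov}. N.~Varopoulos \cite{Var} characterized the solvable Lie groups with polynomial fillings in all dimensions simultaneously. Sharp estimates are known for special families, such as the groups $\mathrm{Sol}_{2k+1}$ \cite{Young} and irreducible nonuniform lattices in higher rank \cite{LY}. We know of no earlier general criterion in a fixed dimension $n\geq3$, even for polycyclic groups.

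The terms with $j=1$ in $\Delta_n$ are an analogue of the tameness condition of R.~Bieri and J.~Groves \cite{BG}, which H.~{\AA}berg \cite{Aberg} studied for groups of finite rank. The terms with $1<j<n$ have no counterpart in dimension two. Example \ref{mixed} shows that they cannot be omitted.

\section{Strategy and terminology}

\subsection{Strategy for proving Theorem \ref{main}}

We turn polynomial filling into the vanishing of an ordinary homology group, that of a complex of polynomially bounded sequences of chains. This makes exact sequences available. For other homological approaches to polynomial filling, see \cite{SW} and the references given there.

Let $N=\prod_v\exp\fn_v$. Above each $x\in V$ we place the chain complex of $N$, with a norm depending on $x$, and we divide it by a normal subgroup $L$. When $L=1$, the resulting complex models $G$. When $L=N$, \textbf{Proposition \ref{vanest}} identifies its homology in terms of $H_*(\fn_v)$, after which only the topology of convex polyhedra is involved.

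The passage from $L=N$ to $L=1$ is \textbf{Proposition \ref{vanish}}. We show that central subgroups of $N/L$ act nilpotently on the homology, so that the homology is detected by its coinvariants. To prove nilpotence, we remove one line at a time from $N$, at the price of imposing a half-space condition on $x$. This continues until an element of the second center has become central, as in Kirillov's lemma \cite{Kir}.

The lower bound is \textbf{Proposition \ref{lower}}. There we cut a filling along a well-placed hypersurface, in the spirit of Federer and Fleming. Section 6 transfers both results to $G$.

\subsection{Notation and terminology}

We write $a\pl b$ if $a\le Cb^C$. Here and below, $C$ denotes a constant depending only on the groups and the degrees under consideration. A set \emph{positively spans} the cone of its nonnegative linear combinations.

Fix a finite set $\Sigma\ni\infty$ of places and a lattice in $V$. A \emph{graded group} is a product $N=\prod_{v\in\Sigma}\exp\fn_v$, where $\fn_v$ is any finite-dimensional nilpotent $\Q_v$-Lie algebra graded by $V^*$. For $v=p$, we require that the weights take values in $\Z\log p$ on the lattice. The sets $W_j(N)$ and $\Delta_n(N)$ are defined as before. Subgroups of graded groups are understood to come from graded subalgebras. A \emph{line} is a one-dimensional subgroup.

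For $g\in N$ and $x\in V$, put
\[
|g|_x=1+\sum_{v,\gamma}e^{-\gamma(x)}\|(\log g)_{v,\gamma}\|,\qquad |g|=|g|_0,\qquad \lambda(g)=1+\log|g|.
\]
The Baker--Campbell--Hausdorff formula gives $|gh|_x\pl|g|_x|h|_x$, uniformly in $x$.

For any set $Y$, we let $C(Y)$ be the complex with $q$-simplices $Y^{q+1}$. Two maps between sets induce chain maps that are homotopic by the \emph{prism operator}. This operator, like the Eilenberg--Zilber maps and homotopies, is given in each degree by a fixed finite formula.

\section{Preliminary results about normed complexes}

\subsection{Polynomial homology}

A \emph{normed group} is an abelian group with a symmetric subadditive function $\|\cdot\|$ that is $0$ at $0$ and at least $1$ elsewhere. A homomorphism $f$ is \emph{bounded} if $\|f(a)\|\pl\|a\|$. Given normed groups $A_s$ and numbers $\ell(s)\geq1$, called \emph{costs}, we norm $\bigoplus A_s$ by $\sum\ell(s)\|a_s\|$. If every $A_s$ is $\Z$, the sum is called \emph{free}. In particular, the tensor product of a free normed group with any normed group is normed. A \emph{normed complex} is a nonnegatively graded complex of normed groups with bounded differentials.

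Let $PA$ be the group of sequences $(a_R)_{R\geq1}$ in $A$ whose norms grow at most polynomially in $R$. For a normed complex $X$, put $\HH_q(X)=H_q(PX)$. We call $X$ \emph{exact in degree $q$} if $\HH_q(X)=0$, and \emph{acyclic} if this holds for all $q$. An \emph{equivalence} is a bounded chain map whose mapping cone is acyclic. Since $P$ commutes with finite sums, mapping cones and first-quadrant double complexes yield the usual exact and spectral sequences.

Suppose that a graded group acts on $X$ with $\|gc\|\pl\lambda(g)\|c\|$. Let $\cZ=(Z_1,\dots,Z_k)$ be a list of central lines. A \emph{$\cZ$-operator of order $e$} is a product
\[
\xi=\prod_{i=1}^k\prod_{s=1}^e(z_{is}-1),\qquad z_{is}\in Z_i,
\]
and we put $\lambda(\xi)=1+\sum\lambda(z_{is})$. A subquotient of $\HH_q(X)$ is \emph{$\cZ$-null} if, for some $e$, it is annihilated by all sequences $(\xi_R)$ of such operators with $\lambda(\xi_R)$ of polynomial growth. For the empty list, null means zero. Nullity is preserved by subquotients, by extensions, and by lengthening the list.

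\begin{lemma}\label{quant}
The group $\HH_q(X)$ is $\cZ$-null if and only if there is an $e$ with the following property: for every $q$-cycle $z$ and every $\cZ$-operator $\xi$ of order $e$, we have $\xi z=\partial b$ with $\|b\|\pl\lambda(\xi)\|z\|$.

Hence the nullity of $\HH_q(\bigoplus X_s)$ persists if summands are omitted or repeated, or if their costs are increased. Moreover, if $X$ is exact below degree $q$ and $F$ is free and zero below degree $q'$, then $F\otimes X$ is exact below degree $q+q'$.
\end{lemma}

\begin{proof}
The condition is clearly sufficient. Suppose that it fails for $e$. For each $R$, consider the least filling norms of the cycles $\xi z$ with $\lambda(\xi)\|z\|\le R$. Choose a pair for which this norm is at least half of the supremum or at least $2^R$. The resulting sequence is not a boundary in $PX$.

The bound passes to direct sums because $\sum a_s^C\le(\sum a_s)^C$. The last assertion follows by filtering by the degree in $F$.
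\end{proof}

The same argument converts the nullity of a cokernel into a polynomial estimate. We use these translations freely.

\subsection{Universal homotopies}

For an abelian group $A$, let $B(A)=C(A)/A$ be its bar complex. We have $B(A)=B(0)\oplus\rB(A)$, where the reduced complex $\rB(A)$ begins in degree one. A map is \emph{universal} if it sends $(g_0,\dots,g_q)$ to a fixed integral combination of simplices $(g_0w_0,g_0w_1,\dots)$, the $w_i$ being fixed words in the elements $g_0^{-1}g_i$ and in any given parameters.

\begin{lemma}\label{univ}
Fix positive integers $c$ and $s$.
\begin{enumerate}[{\rm (i)}]
\item There is an $e$ with the following property. If $K$ is nilpotent of class at most $c$, $L\unlhd K$, and $y_1,\dots,y_e\in K$ are central modulo $L$, then $\prod(y_i-1)$ is null-homotopic on $C(K)/L$ in degrees $\le s$. The homotopy is universal, with the $y_i$ as parameters.
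\item Let $[l]$ be induced by multiplication by an integer $l$ on an abelian group $A$. A power of $\prod_{j=1}^s([l]-l^j)$ is universally null-homotopic on $\rB(A)$ in degrees $\le s$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use acyclic models. For (i), suppose that $\xi=\prod(y_i-1)$ and a homotopy $h$ have been found in degrees $<q$. Let $K$ be free nilpotent of class $c$ on $g_1,\dots,g_q$, the $y_i$, and further elements $y_1',\dots,y'_{e'}$. Let $L$ be the least normal subgroup modulo which the $y_i$ and $y_i'$ are central. For $\sigma=(1,g_1,\dots,g_q)$, the chain $\xi\sigma-h\partial\sigma$ is a cycle in $C(K)/L$, so it represents an element of $H_q(L)$.

The action of $K$ on $H_q(L)$ is nilpotent, with class bounded in terms of $c$ and $q$ alone. This follows from the spectral sequences of the central series $L\cap\gamma_iK$. If $e'$ is that bound, then $\xi'=\prod(y_i'-1)$ turns our cycle into a boundary. A chain that it bounds gives the formula in degree $q$ for the operator $\xi'\xi$, and we use $\xi'h$ in lower degrees.

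The proof of (ii) is the same, because $[l]$ acts on $H_j(\Z^r)$ as $l^j$.
\end{proof}

\subsection{Complexes over $V$}

A \emph{system} is a complex $F$ with a norm $\|\cdot\|_x$ for every $x\in V$, such that $\|a\|_y\pl e^{|x-y|}\|a\|_x$ and $\|\partial a\|_x\pl(1+|x|)\|a\|_x$. Boundedness and equivalence for systems refer to $\bigoplus_x(F,\|\cdot\|_x)$, with costs $1+|x|$. We define
\[
\Tot F=C(V)\otimes F,\qquad
\|\sigma\otimes a\|=(1+|x_0|)\,e^{\diam\sigma}\,\|a\|_{x_0},
\]
where $x_0$ is the first vertex of $\sigma$. By Lemma \ref{quant}, an equivalence of systems remains one after tensoring with a free system and applying $\Tot$.

For $\alpha\in V^*$ and $a\in[-\infty,\infty)$, put
\[
w_{\alpha,a}(x)=\max\{1,e^{a-\alpha(x)}\}.
\]
Thus $w_{\alpha,a}$ penalizes points outside the half-space $\alpha\geq a$. We write $wF$ for the system $F$ with its norms multiplied by $w$. Let
\[
T_\alpha(a)=\Cone(w_{\alpha,a}\Z\to\Z).
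\]
It has a basis $e_1,e_0$ with $\partial e_1=e_0$. Set $T_\alpha=\bigoplus_aT_\alpha(a)$, with costs $1+\max\{a,0\}$. For a finite list $\cA$ in $V^*$, set $T_\cA=\bigotimes_{\alpha\in\cA}T_\alpha$. The empty list positively spans the zero subspace.

\begin{lemma}\label{poly}
$\Tot T_\cA$ is exact in degree $q$ unless $\cA$ positively spans a subspace of dimension $q$.
\end{lemma}

\begin{proof}
It suffices to fill a cycle $z$ of norm at most $R$ in one summand, with levels $a_\alpha\le R$. This summand is $\bigoplus_{I\subseteq\cA}C(V)e_I$. Put $P_\alpha=\{\alpha\geq a_\alpha-C\log R\}$ and $P_I=\bigcap_{\alpha\in I}P_\alpha$. Then $z$ lies in the subcomplex $\bigoplus C(P_I)e_I$, on which the penalties are $\pl R$.

By Hoffman's bound \cite{Hoffman}, each nonempty $P_I$ contains a point of norm $O(R)$. Homotheties toward that point, taken in steps of length at most one, contract $C(P_I)$ with polynomial bounds. Our subcomplex is therefore equivalent, with bounds polynomial in $R$, to the finite complex $\bigoplus_{P_I\neq\emptyset}\Z e_I$. There are only finitely many possibilities for the latter.

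By the nerve theorem, this complex computes $H_*(V,\bigcup P_\alpha)$. The complement of $\bigcup P_\alpha$ is an open convex polyhedron. The relative homology vanishes unless this polyhedron is nonempty and bounded modulo its lineality space. In that event, $\cA$ positively spans a subspace, and the homology is concentrated in the dimension of that subspace.
\end{proof}

We give $\Q_v$ a \emph{fine} norm $1+|s|$ and a \emph{coarse} norm $1+\log(1+|s|)$, for $s\ne0$. Superscripts $f$ and $c$ indicate which norm is meant. Put
\[
\tau_v=\Cone(\Q_v^f\to\Q_v^c).
\]
The system $\tau_{v,\beta}$ is defined in the same way, with fine norm $1+|s|e^{-\beta(x)}$ at $x$.

To resolve $\tau_v$, let $\varpi=\varpi_v$ be $2$ if $v=\infty$ and $1/p$ if $v=p$. Let $\Lambda$ be free abelian on the symbols $g_m$, $m\in\Z$. Give $g_m$ coarse cost $1+|m|$ and fine cost $(1+|m|)\max\{1,|\varpi|^m\}$, and put $D=\Cone(\Lambda^f\to\Lambda^c)$. Let $\sh g_m=g_{m-1}$. For $j\geq1$, let $f_j=1-2^j\sh$ if $v=\infty$, and $f_j=p^j-\sh$ if $v=p$.

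\begin{lemma}\label{resolve}
The map $g_m\mapsto\varpi^{jm}$ induces an equivalence $\Cone(f_j:D\to D)\to\tau_v$.
\end{lemma}

\begin{proof}
We must show that
\[
0\to P\Lambda^c/P\Lambda^f\xrightarrow{\ f_j\ }P\Lambda^c/P\Lambda^f\to P\Q_v^c/P\Q_v^f\to0
\]
is exact. Injectivity holds because $f_j$ preserves the largest index occurring in an element. Surjectivity follows from expansion in base $\varpi^j$.

Suppose that $a=\sum a_mg_m$ has coarse norm at most $R$ and that its image has absolute value at most $R$. For $m>1+\log_2R$, put $b_m=\kappa\sum_{i\geq m}a_i\varpi^{j(i-m)}$, where $\kappa=1$ if $v=\infty$ and $\kappa=p^{-j}$ if $v=p$. Each $b_m$ is an integer between $-2R$ and $2R$. Moreover, $a-f_j(\sum b_mg_m)$ involves only indices $\le1+\log_2R$, so its fine norm is $\pl R$.
\end{proof}

\begin{corollary}\label{tau}
$\Tot(\tau_{v,\beta}\otimes T_\cA)$ is exact in degree $q$ unless $\cA\cup\{\beta\}$ positively spans a subspace of dimension at most $q$.
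\end{corollary}

\begin{proof}
Apply Lemma \ref{resolve} at $x$, shifting the index $m$ by $O(1+|x|)$. This shows that $\tau_{v,\beta}$ is equivalent to the cone of an endomorphism of $\bigoplus_mT_\beta(m\log|\varpi|)$, with costs $1+|m|$. Now use Lemma \ref{poly}.
\end{proof}

\section{Preliminary results about nilpotent groups}

Let $L$ be a normal subgroup of a graded group $N$. We make $C(N)/L$ into a free system in two ways. The simplex $(g_0,\dots,g_q)$ costs
\[
\lambda(g_0L)\max_{i,j}|g_i^{-1}g_j|_x\ \text{ in }C^f(N,L),\qquad
\lambda(g_0L)\max_{i,j}\lambda(g_i^{-1}g_j)\ \text{ in }C^c(N,L).
\]
The identity map from the first to the second is bounded. We set
\[
\Omega(N,L)=\Cone\bigl(C^f(N,L)\to C^c(N,L)\bigr).
\]
The group $N/L$ acts on these systems by left translation. For $L=N$ and $x=0$, we write $B^f(N)$, $B^c(N)$, and $\Omega(N)$. The aim of this section is to compute $\Omega(N,N)$ by means of the van Est map.

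Given $g_0,\dots,g_q\in N$ and barycentric coordinates $t_i$, there is a unique $g$ with $\sum t_i\log(g^{-1}g_i)=0$. Solving along the lower central series shows that $g$ depends polynomially on the data. These polynomial simplices are compatible with faces, degeneracies, translations, and homomorphisms. Integrating left-invariant forms over them defines a chain map
\[
I:C(N)/N\longrightarrow{\textstyle\bigwedge^+}\fn:=\bigoplus_v{\textstyle\bigwedge^{\geq1}}\fn_v
\]
to the Chevalley--Eilenberg complex; at finite places, the polynomials are integrated formally. The map $I$ is natural and carries shuffle products to exterior products. We give $\bigwedge^+\fn$ fine and coarse norms, as for $\tau_{v,\beta}$ on each weight space, and denote the resulting cone by $\Omega(\fn)$. Then $I$ induces a bounded map $\Omega(N,N)\to\Omega(\fn)$.

\begin{proposition}\label{vanest}
The map $I:\Omega(N,N)\to\Omega(\fn)$ is an equivalence of systems. Consequently, $\Omega(N,N)$ is equivalent to a finite sum of shifted systems $\tau_{v,\beta}[j]$, one for each element of a homogeneous basis of $H_j(\fn_v)$, $j\geq1$.
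\end{proposition}

The proof requires three lemmas. The first is a form of Moore's comparison argument.

\begin{lemma}\label{descent}
Let $\Psi_\bullet$ be a simplicial normed complex with acyclic total complex. Assume that, whenever $\Psi_0$ is exact below degree $q$, the degeneracy maps $\Psi_0\to\Psi_i$ are surjective on homology in degrees $\le q$. Then $\Psi_0$ is acyclic.
\end{lemma}

\begin{proof}
If $\Psi_0$ is exact below $q$, then so is every $\Psi_i$. Hence $d_0-d_1:\HH_q(\Psi_1)\to\HH_q(\Psi_0)$ is surjective. But $d_0$ and $d_1$ agree on the image of the degeneracy map, so $\HH_q(\Psi_0)=0$.
\end{proof}

We apply this to central extensions $Z\to K\to\bar K$ that have a set-theoretic section distorting lengths polynomially. The fiber powers $Z^i\times K$ of $K\to\bar K$ form a simplicial group. The section gives a bounded contraction in each bar degree, so the total complex of $B(Z^\bullet\times K)$ is equivalent to $B(\bar K)$.

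\begin{lemma}\label{dilate}
Let $A$ be an abelian group with a length $\ell\geq1$ satisfying $\ell(a\pm b)\pl\ell(a)\ell(b)$. Suppose that multiplication by $\varpi_v$ defines an endomorphism $\delta$ of $A$, and that $\ell(\delta^ka)\pl(1+k)\ell(a)$ for all $k\geq0$. Then $\rB(A)\otimes\tau_v$ is acyclic.
\end{lemma}

\begin{proof}
Let $\mathbf M=\HH_q(\rB(A)\otimes D)$. This is the homology of the complex
\[
P(\rB(A)\otimes\Lambda^c)/P(\rB(A)\otimes\Lambda^f).
\]
By Lemma \ref{resolve}, it suffices to show that $f_1$ is bijective on $\mathbf M$.

If $v=p$, then $[p]$ is invertible on $\mathbf M$, and Lemma \ref{univ}(ii) implies that $p$ is invertible too. In all cases, that lemma shows that a product of operators $\delta-\varpi^j$, $j\geq1$, annihilates $\mathbf M$. Filter $\mathbf M$ by the kernels of the partial products.

The operator $1-\delta\sh^j$ is an automorphism of the displayed complex. Its inverse is $\sum_k\delta^k\sh^{jk}$, truncated after polynomially many terms, when all indices have become negative. It commutes with $\delta$, so it is bijective on each factor of the filtration. On a factor where $\delta=\varpi^j$, it equals $1-(\varpi\sh)^j$. Hence its divisor $1-\varpi\sh$ is bijective there, and so is $f_1$.
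\end{proof}

\begin{lemma}\label{line}
Let $U=\Q_v$ and $w\in\Sigma$.
\begin{enumerate}[{\rm (i)}]
\item $\rB^c(U)\otimes\tau_w$ is acyclic. So is $\rB^f(U)\otimes\tau_w$ if $w\neq v$.
\item The map $\rB^f(U)\otimes\tau_v\to\tau_v[1]$ given by $(0,a)\otimes s\mapsto as$ is an equivalence.
\item $I:\Omega(U)\to\tau_v[1]$ is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (i) follows from Lemma \ref{dilate}, since $|\varpi_w|_v\le1$ for $w\neq v$.

For (ii), let $K=\prod_{w\in\Sigma}\Q_w$ and $A=\Z[1/p:p\in\Sigma]$, both with the fine length. The compact group $K/A$, with constant length, satisfies the hypothesis of Lemma \ref{dilate}. Set
\[
\Psi_i=\Cone\bigl(B(A^i\times A)\to B(A^i\times K)\bigr)\otimes\tau_v.
\]
The total complex is equivalent to $\rB(K/A)\otimes\tau_v$, which is acyclic. Also, $\Psi_i$ is equivalent to $B(A^i)\otimes\Psi_0$, so Lemmas \ref{quant} and \ref{descent} show that $\Psi_0$ is acyclic. Combining this with (i), we find that $\rB(A)\otimes\tau_v\to\rB^f(U)\otimes\tau_v$ is an equivalence.

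It remains to prove (ii) with $A$ in place of $U$. A chain of norm at most $R$ involves only a cyclic subgroup $l^{-1}\Z$ with $l\pl R$. The complex $\rB(l^{-1}\Z)$ is homotopy equivalent to $\Z[1]$ by subdivision of the line, with polynomial bounds. Multiplication by $l^{-1}$ and its inverse are likewise polynomially bounded on $\tau_v$. This proves (ii).

For (iii), put $F=\rB^f(U)$ and let $\delta$ be multiplication by $\varpi_v$. We claim that $\sigma\otimes g_m\mapsto\delta^m\sigma$ induces an equivalence
\begin{equation}\label{tel}
\Cone(1-\delta\sh:F\otimes D\to F\otimes D)\longrightarrow\Omega(U).
\end{equation}
Indeed, for each simplex $\sigma$, the elements $\delta^{-m}\sigma\otimes g_m$ are the vertices of a line whose edges are given by $1-\delta\sh$. For either norm on $\Lambda$, the least cost of a vertex is polynomially equivalent to the corresponding cost of $\sigma$. In addition, the cost of a segment is polynomially bounded by the costs of its ends. The claim follows.

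Let $\mathbf M_q=\HH_q(F\otimes D)$. Lemma \ref{univ}(ii) shows that $\mathbf M_q$ is a $\Q$-vector space, and that it is a finite sum of generalized eigenspaces of $\delta$ with eigenvalues $\varpi^j$, $j\geq1$. By (ii) and Lemma \ref{resolve}, each $1-\varpi^j\sh$ is bijective on $\mathbf M_q$ for $q\geq2$ and injective on $\mathbf M_1$. On the $j$th generalized eigenspace, $1-\delta\sh$ differs from $1-\varpi^j\sh$ by a commuting nilpotent operator. Hence $1-\delta\sh$ has the same properties, and \eqref{tel} shows that $\Omega(U)$ is exact in degrees $\geq2$.

In degree one, $I$ is an isomorphism on homology, because $\sum(0,a_i)$ is homologous to $(0,\sum a_i)$ at polynomial cost. In degree zero, both sides vanish.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanest}]
A lattice point $x$ defines an automorphism of $N$ that carries $|\cdot|_0$ to $|\cdot|_x$ and changes $\lambda$ by a factor $O(1+|x|)$. Since $I$ is natural, we may assume that $x=0$. We induct on $\dim N$. Let $Z$ be a central line, defined over $\Q_v$, with Lie algebra $\mathfrak z$.

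First, $\rB^c(N)\otimes\tau_w$ is acyclic for every $w$. This follows by induction from Lemma \ref{descent}, applied to $\rB^c(Z^\bullet\times N)\otimes\tau_w$; the degeneracy maps are equivalences by Lemma \ref{line}(i).

Now let $\Phi(N)$ be the cone of $I$. The total complex of $\Phi(Z^\bullet\times N)$ is equivalent to $\Phi(N/Z)$, where a linear section is used on the Lie algebra side. It is therefore acyclic. Suppose that $\Phi(N)$ is exact below $q$. We will show that $\Phi(Z\times N)/\Phi(N)$ is exact in degrees $\le q$. By iteration, this verifies the hypothesis of Lemma \ref{descent}.

Up to equivalence, $\Omega(Z\times N)$ is the sum of $\Omega(N)$, $\Omega(Z)$, and
\[
\Cone\bigl(\rB^f(Z)\otimes\rB^f(N)\to\rB^c(Z)\otimes\rB^c(N)\bigr).
\]
The summand $\Omega(Z)$ is handled by Lemma \ref{line}(iii). By that lemma and the preceding paragraph, $\Omega(Z)\otimes\rB^c(N)$ is acyclic. So the last summand is equivalent to $\rB^f(Z)\otimes\Omega(N)$. On it, $I$ is the composite
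\[
\rB^f(Z)\otimes\Omega(N)\longrightarrow\rB^f(Z)\otimes\Omega(\fn)\longrightarrow\mathfrak z\wedge\Omega(\fn_v).
\]
The second map is an equivalence by Lemma \ref{line}(i) and (ii). The cone of the first is $\rB^f(Z)\otimes\Phi(N)$, which is exact in degrees $\le q$ by Lemma \ref{quant}. Hence $\Phi(N)$ is acyclic.

The last assertion follows by splitting $\bigwedge^+\fn$ into its homology and a contractible complex, using weight-preserving linear maps.
\end{proof}

\section{Filling cycles in graded groups}

For a list $\cA$ in $V^*$, put
\[
X(N,L,\cA)=\Tot\bigl(\Omega(N,L)\otimes T_\cA\bigr).
\]
Define $X^f(N,L,\cA)$ and $X^c(N,L,\cA)$ similarly, and omit $\cA$ when it is empty. There is an exact sequence
\begin{equation}\label{les}
\cdots\to\HH_q(X^f)\to\HH_q(X^c)\to\HH_q(X)\to\HH_{q-1}(X^f)\to\cdots.
\end{equation}
The norm on $C^c(N,L)$ does not depend on $x$. Hence Lemmas \ref{univ}(i) and \ref{poly} give the following facts.
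\begin{enumerate}[(A)]
\item $\HH_q(X^c)$ is $\cZ$-null for every nonempty list $\cZ$ of central lines in $N/L$.
\item $\HH_q(X^c)=0$ unless $\cA$ positively spans a subspace of dimension at most $q$.
\end{enumerate}

\subsection{The upper bound}

\begin{definition}
A subspace $E\le V^*$ containing $\cA$ is \emph{$m$-critical} for $(N,\cA)$ if, for some $j\geq1$ and $\beta\in W_j(N)\cap E$, we have $j+\dim E\le m$ and $E$ is positively spanned by $\{\beta\}\cup\cA\cup(W_1(N)\cap E)$.
\end{definition}

\begin{proposition}\label{vanish}
Let $\cZ$ be a list of central lines in $N/L$. Suppose that no $m$-critical subspace for $(N,\cA)$ contains the weights of all the lines in $\cZ$. Then $\HH_q(X(N,L,\cA))$ is $\cZ$-null for $q\le m$.
\end{proposition}

We only need the case where $L=1$ and both lists are empty, but the induction requires the general statement. In the next two lemmas, $N=U\ltimes N_0$, where $U$ is a line of weight $\alpha$, and $\pi:N\to U$ is the projection.

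\begin{lemma}\label{transfer}
If $\alpha\in E$ and $E$ is $m$-critical for $(N_0,\cA)$ or for $(N_0,\cA\cup\{\alpha\})$, then $E$ is $m$-critical for $(N,\cA)$.
\end{lemma}

\begin{proof}
Work at the place of $U$. The Lie algebra of $U$ acts nilpotently on $H_j(\fn_0)$, and the coinvariants embed in $H_j(\fn)$ by the Hochschild--Serre sequence. Hence $W_j(N_0)\subseteq W_j(N)+\Z_{\geq0}\,\alpha$. Since $\alpha\in W_1(N)\cap E$, the assertion follows.
\end{proof}

\begin{lemma}\label{remove}
Let $L\le N_0$, and let $\cZ$ consist of lines in $N_0/L$ that are central in $N/L$. Suppose that $\HH_q(X^f(N_0,L,\cA\cup\{\alpha\}))$ is $\cZ$-null for $q<m$. Then there is an $e$ with the following property. If $z\in X^f(N,L,\cA)$ is a cycle of degree $<m$, $b\geq C\|z\|$, and $\xi$ is a $\cZ$-operator of order $e$, then
\[
\xi z=y+\partial c,
\]
where $y$ is a cycle in $w_{\alpha,b}X^f(N_0,L,\cA)$, and the norms of $y$ and $c$ are $\pl b\lambda(\xi)$.

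In particular, $\HH_q(X^f(N_0,L,\cA))\to\HH_q(X^f(N,L,\cA))$ has $\cZ$-null cokernel for $q<m$.
\end{lemma}

\begin{proof}
Write $w_a=w_{\alpha,a}$ and $F_0=C^f(N_0,L)$. Let $U_b$ be the ball of radius $e^b$ in $U$. Let $F_b\subseteq C^f(N,L)$ be spanned by the simplices whose vertices project into $U_b$. Since $b\geq C\|z\|$, the cycle $z$ lies in $\Tot(F_b\otimes T_\cA)$. All the estimates below are polynomial in $b$; formally, we sum over $b$ with costs $1+b$.

We have $|u|_x\pl w_b(x)$ for $u\in U_b$. Hence the retraction $g\mapsto g\pi(g)^{-1}$ and its prism operator make $w_bF_0\to w_bF_b$ an equivalence. It therefore suffices to prove that $\Tot(F_b\otimes T_\alpha(b)\otimes T_\cA)$ has $\cZ$-null homology in degrees $<m$.

Form the double complex $C(U_b)\otimes F_b$, and multiply the cost of $(u_0,\dots,u_i)\otimes(g_0,\dots,g_s)$ by $\max_k|u_k^{-1}\pi(g_0)|_x$. For fixed $(g_0,\dots,g_s)$, coning from $\pi(g_0)$ is a bounded contraction of the first factor. So the total complex is equivalent to $F_b$.

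Now fix $(u_0,\dots,u_i)$, and let $e^a$ be its diameter, so that $-\infty\le a\le b+1$. Retract onto the coset $u_0N_0$ by $g\mapsto g\pi(g)^{-1}u_0$, and translate on the left by $u_0^{-1}$. This identifies the corresponding column, up to equivalence, with $w_aF_0$. These maps commute with the lines in $\cZ$.

The function $w_aw_b$ is polynomially equivalent to $w_b$. After tensoring with $T_\alpha(b)$, the column thus becomes $F_0\otimes S$, where $S=\Cone(w_b\Z\to w_a\Z)$. There is an exact triangle
\[
S\longrightarrow T_\alpha(b)\longrightarrow T_\alpha(a)\longrightarrow S[1].
\]
Tensor with $F_0\otimes T_\cA$, apply $\Tot$, and sum over the tuples using Lemma \ref{quant}. By the hypothesis, the $i$th column has $\cZ$-null homology in degrees $<m-1$. For $i=0$, we have $a=-\infty$ and $S=T_\alpha(b)$, so this holds in degrees $<m$. The spectral sequence of the double complex completes the proof.
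\end{proof}

The next lemma says that homology with a nilpotent action is detected by its coinvariants.

\begin{lemma}\label{nak}
Let $Z=L'/L$ be a central line in $N/L$. Suppose that, for all $q\le m$, the group $\HH_q(X(N,L,\cA))$ is $(\cZ,Z)$-null and $\HH_q(X(N,L',\cA))$ is $\cZ$-null. Then $\HH_q(X(N,L,\cA))$ is $\cZ$-null for $q\le m$.
\end{lemma}

\begin{proof}
Write $X$ and $X'$ for the two complexes. In each degree, $X$ is a free $\Z[Z]$-module with coinvariants $X'$, and $N/L\to N/L'$ has a polynomial section. Hence $X'$ is equivalent to the total complex of the bar construction $\bigoplus_{Z^\bullet}X$, in which $(z_1,\dots,z_i)$ costs $\prod\lambda(z_k)$.

We induct on $q$. By Lemma \ref{quant}, the rows below $q$ in the spectral sequence are $\cZ$-null. Therefore $E^2_{0,q}$ is $\cZ$-null. Thus, for every $q$-cycle $c$ and every $\cZ$-operator $\xi$ of a certain fixed order,
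\[
\xi c=\sum_i(z_i-1)c_i+\partial b.
\]
Here $z_i\in Z$, the $c_i$ are cycles, and $\|b\|+\sum\lambda(z_i)\|c_i\|\pl\lambda(\xi)\|c\|$. Let $e$ be the order in the hypothesis on $X$. Iterate this identity $e$ times, and then apply one more $\cZ$-operator of order $e$. Every term becomes a boundary at polynomial cost.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanish}]
We induct on $\dim N$ and, for fixed $N$, on $\dim N/L$.

Suppose that $L=N$, so that $\cZ$ is empty. By Proposition \ref{vanest} and Corollary \ref{tau}, nonzero homology in a degree $q\le m$ requires a weight $\beta\in W_j(N)$ such that $\cA\cup\{\beta\}$ positively spans a subspace of dimension at most $q-j$. That subspace would be $m$-critical.

Suppose now that $L\neq N$. It suffices to find a nonempty list $\cZ'$ of central lines in $N/L$ such that
\begin{equation}\label{goal}
\HH_q(X^f(N,L,\cA))\text{ is }(\cZ,\cZ')\text{-null for }q<m.
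\end{equation}
Indeed, by \eqref{les} and (A), $\HH_q(X(N,L,\cA))$ is then $(\cZ,\cZ')$-null for $q\le m$. Lemma \ref{nak} removes the lines of $\cZ'$ one at a time. Its second hypothesis is supplied by the induction on $\dim N/L$, and is automatic if a line in $\cZ$ becomes trivial.

\medskip
\emph{Case 1: $N/L$ is abelian.}
Write $N=U\ltimes N_0$ with $L\le N_0$, where $U$ is a line of weight $\alpha$. Let $\cZ_0$ consist of the lines in $\cZ$ whose weight is not $\alpha$; they lie in $N_0/L$. By Lemma \ref{transfer}, no $m$-critical subspace for $(N_0,\cA\cup\{\alpha\})$ contains the weights of $\cZ_0$. So, by induction, $\HH_q(X(N_0,L,\cA\cup\{\alpha\}))$ is $\cZ_0$-null for $q\le m$.

The corresponding complex $X^c$ has $\cZ_0$-null homology in degrees $<m$. If $\cZ_0$ is nonempty, this is (A). Otherwise it is (B), because a subspace of dimension $<m$ positively spanned by $\cA\cup\{\alpha\}$ would be $m$-critical for $(N,\cA)$, with $\beta=\alpha$, and would contain the weights of $\cZ$. By \eqref{les}, Lemma \ref{remove} applies to $\cZ_0$.

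Let $u_1,\dots,u_e\in U$, with $e$ as in Lemma \ref{univ}(i), and take $b=C\|z\|+\sum\lambda(u_i)$ in Lemma \ref{remove}. Then $|u_i|_x\pl w_{\alpha,b}(x)$. Hence the universal homotopy fills $\prod(u_i-1)y$ at polynomial cost. This proves \eqref{goal} with $\cZ'=(U)$.

\medskip
\emph{Case 2: $N/L$ is not abelian.}
Choose a homogeneous element $y$, of weight $\eta$, that lies in the second center of the Lie algebra of $N/L$ but is not central. Let $Y$ be its line. The centralizer of $y$ is a graded ideal containing all commutators. Choose homogeneous elements $u_1,\dots,u_d$, of weights $\alpha_1,\dots,\alpha_d$, that form a basis modulo this ideal. Adjoining them one at a time gives normal subgroups
\[
N=N^0>N^1>\dots>N^d\geq L,\qquad N^{i-1}=U_i\ltimes N^i,
\]
where $U_i$ is the line through a lift of $u_i$ and $Y$ is central in $N^d/L$. The element $[u_i,y]$ spans a central line $Z_i'$ of weight $\alpha_i+\eta$. Put $\cZ'=(Z_1',\dots,Z_d')$ and $\cZ^+=(\cZ,\cZ')$.

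Let $E$ be a subspace containing the weights of $\cZ^+$. If $E$ contains one of $\eta,\alpha_1,\dots,\alpha_d$, then it contains them all. Repeated use of Lemma \ref{transfer} now shows that $E$ is not $m$-critical for any $(N^i,\cA\cup\{\alpha_i\})$. It also shows that $E$ is not $m$-critical for $(N^d,\cA)$ if $\eta\in E$. By induction, \eqref{les}, and (A), we obtain for $q<m$:
\begin{itemize}
\item $\HH_q(X^f(N^i,L,\cA\cup\{\alpha_i\}))$ is $\cZ^+$-null for $1\le i\le d$;
\item $\HH_q(X^f(N^d,L,\cA))$ is $(\cZ^+,Y)$-null.
\end{itemize}
Applying Lemma \ref{remove} $d$ times, we conclude that $\mathbf M=\HH_q(X^f(N,L,\cA))$ is annihilated by $\mathfrak a^e\mathfrak i_Y^e$ for some $e$. Here $\mathfrak i_Y$ is the augmentation ideal of the group of sequences in $Y$ with $\lambda$ of polynomial growth, and $\mathfrak a$ is the product of the analogous ideals for the lines in $\cZ^+$.

The submodule $\mathfrak a^e\mathbf M$ is invariant under $N/L$. It is therefore also annihilated by $\mathfrak i_{Y'}^e$, where $Y'$ is the conjugate of $Y$ by $\exp u_1$. The groups $Y$ and $Y'$ commute, and their product contains $Z_1'$. Thus $\mathfrak i_{Z_1'}$ lies in the ideal generated by $\mathfrak i_Y$ and $\mathfrak i_{Y'}$, and $\mathfrak i_{Z_1'}^{2e}$ annihilates $\mathfrak a^e\mathbf M$. Since $Z_1'$ belongs to $\cZ^+$, this proves \eqref{goal}.
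\end{proof}

\begin{corollary}\label{upper}
If $0\notin\Delta_n(N)$, then $X(N,1)$ is exact in degrees $\le n$, and reduced cycles of degree $<n$ in $X^f(N,1)$ have fillings of polynomially bounded norm.
\end{corollary}

\begin{proof}
If $E$ were $n$-critical for $(N,\emptyset)$, then $-\beta$ would be a nonnegative combination of elements of $W_1\cap E$. By Carath\'eodory's theorem, at most $\dim E\le n-j$ of them would suffice, giving $0\in\Delta_n$. So Proposition \ref{vanish} applies. The second assertion follows because $X^c(N,1)$ contracts onto $\Z$ with polynomial bounds.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{lower}
Suppose that $0\in\Delta_n(N)$. Then, for some $L\unlhd N$, $q\le n$, and $c>0$, and for all large $R$, the complex $X(N,L)$ contains a $q$-cycle of norm $\pl R$ all of whose fillings have norm at least $e^{cR}$.
\end{proposition}

\begin{proof}
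By Carath\'eodory's theorem, there is a relation $-\beta=\sum_{i=1}^k\mu_i\alpha_i$ with $\beta\in W_j$, $j+k\le n$, all $\mu_i>0$, and $\alpha_1,\dots,\alpha_k\in W_1$ linearly independent. We allow $k=0$. Choose graded epimorphisms $\pi_i:N\to U_i$ onto lines of weight $\alpha_i$. Put $N^i=\bigcap_{s\le i}\ker\pi_s$ and $L=N^k$, and split $N^{i-1}=U_i\ltimes N^i$.

The Hochschild--Serre sequence gives $W_j(N^{i-1})\subseteq W_j(N^i)\cup(W_{j-1}(N^i)+\alpha_i)$, where $W_0=\{0\}$. After decreasing $j$ and increasing some of the $\mu_i$, we may therefore assume that $\beta\in W_j(L)$. We still have $j\geq1$, since $\beta\neq0$ when $k>0$. Choose a Lie algebra cycle $\eta$ of $L$, of degree $j$ and weight $\beta$, over some $\Q_v$. Choose a cocycle $\omega$ with $\omega(\eta)=1$ that vanishes on the other weight spaces.

Write $w_i=w_{\alpha_i,0}$ and $T_i=T_{\alpha_i}(0)$, and set
\begin{align*}
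X_i&=\Tot\bigl(\Omega(N^i,L)\otimes T_1\otimes\dots\otimes T_i\bigr),\\
X_i'&=\Tot\Cone\bigl(w_1\cdots w_i\,C^f(N^i,L)\to C^c(N^i,L)\bigr).
\end{align*}
Taking the coefficient of $e_1\otimes\dots\otimes e_1$ is a bounded map $X_i\to X_i'$ of degree $-i$ that commutes with $\partial$ up to sign.

For a $j$-chain $y\in X_k'$, let $\hat\omega(y)$ be the value of $\omega I$ on the coarse component of $y$ lying over the vertices of $V$. Then $\hat\omega(\partial b)$ is, up to sign, the value of $\omega I$ on the corresponding fine component of $b$. Since $e^{\beta(x)}\le\prod w_i(x)^{\mu_i}$, it follows that
\begin{equation}\label{period}
|\hat\omega(\partial b)|\pl\|b\|.
\end{equation}
The same estimate holds in the corresponding Lie algebra complex.

\medskip
\emph{Step 1: A cycle with a large period.}
Choose $v_1,\dots,v_k\in V$ dual to the $\alpha_i$. Let $\gamma_i$ be the path from $-Rv_i$ to $0$ made of $R$ equal steps. Let $\zeta$ be the product of the chains $(0)\otimes e_1-\gamma_i\otimes e_0$, formed using shuffles and addition in $V$. Then $\zeta$ is a $k$-chain of norm $\pl R$ in $\Tot(T_1\otimes\dots\otimes T_k)$. Its boundary lies where $\beta\geq\mu R$, with $\mu=\min\mu_i$. If $k=0$, we take $\zeta=(0)$ and $\mu=1$.

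Take $s\in\Q_v$ with $|s|$ comparable to $e^{\mu R}$. The pair with coarse component $\zeta\otimes s\eta$ and fine component $\pm\partial\zeta\otimes s\eta$ is a cycle of norm $\pl R$ in the Lie algebra version of $X_k$. Proposition \ref{vanest} lifts it, up to the boundary of a chain of norm $\pl R$, to a cycle $z_k\in X_k$ of degree $q=j+k$ and norm $\pl R$. By \eqref{period}, its image $y_k\in X_k'$ satisfies
\begin{equation}\label{big}
|\hat\omega(y_k)|\geq e^{\mu R/2}\qquad\text{for large }R.
\end{equation}

\medskip
\emph{Step 2: Removing the factors $T_i$.}
Let $u$ be the element $1$ of the field underlying $U_i$. By Lemma \ref{univ}(i), some power $(u-1)^e$ has a universal null-homotopy $h$ on $C(N^{i-1})/L$ in degrees $\le n$. We have $|u|_x\pl w_i(x)$. Hence, with the appropriate sign, the formula
\[
a_0\otimes e_0+a_1\otimes e_1\longmapsto(u-1)^ea_0\pm ha_1
\]
defines a bounded chain map $X_i\to X_{i-1}$ in these degrees. Starting from $z_k$, we obtain cycles $z_i\in X_i$ of norm $\pl R$. Their images $y_i\in X_i'$ satisfy
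\[
y_{i-1}=(u-1)^ea\pm hy_i,
\]
where $a$ is a chain supported on $N^i$. Note that $y_0=z_0$ lies in $X(N,L)$.

\medskip
\emph{Step 3: Cutting a filling.}
Suppose that $y_{i-1}=\partial b$ with $\|b\|\le K$, where $K\geq R$. We claim that $y_i$ has a filling in $X_i'$ of norm $\pl K$.

Choose $f:U_i\to\{0,1\}$ as follows. If $U_i$ is $p$-adic, let $f$ vanish precisely on a fixed ball about $0$ that contains none of $1,\dots,e$. If $U_i$ is real, let $f$ be the indicator function of $(\theta,\infty)$. Here $\theta\in(0,1)$ is chosen at distance at least $1/(CK)$ from the $\pi_i$-coordinates of all vertices of $b$. Such a $\theta$ exists because $b$ is integral and so has at most $CK$ vertices.

Let $\varphi$ multiply a simplex $(g_0,\dots,g_s)$ by $f(\pi_ig_0)$, and let $r(g)=g\pi_i(g)^{-1}$ be the retraction onto $N^i$. The map $\kappa=r(\partial\varphi-\varphi\partial)$ anticommutes with $\partial$. It vanishes on a simplex unless $f(\pi_ig_0)\neq f(\pi_ig_1)$.

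Consider such a simplex in the fine component of $b$, lying over $x$. Its first edge has $\pi_i$-length at least $1/(CK)$, which forces $w_i(x)\pl K$. That edge also passes within a bounded distance of $0$ in $U_i$. Therefore $|\pi_ig_t|_x\pl K$ for all $t$. On the coarse component, $\kappa$ is bounded in any case. Thus $\kappa b$ has norm $\pl K$ in $X_i'$.

The simplices of $(u-1)^ea$ lie in cosets of $N^i$, so $\kappa$ annihilates them. Also, $\partial hy_i=(u-1)^ey_i$ and $\varphi(u-1)^ey_i=(u-1)^ey_i-(-1)^ey_i$. Consequently,
\[
\pm\partial\kappa b=\kappa hy_i=\partial\bigl(r(\varphi-1)hy_i\bigr)+(-1)^ey_i.
\]
The chain $r(\varphi-1)hy_i$ has norm $\pl R$ in $X_i'$, because the fine norm there includes the factor $w_i$. This proves the claim.

\medskip
It follows that a filling of $z_0$ of norm at most $K$, where $K\geq R$, yields a filling of $y_k$ of norm $\pl K$. By \eqref{period} and \eqref{big}, we have $K\geq e^{cR}$.
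\end{proof}

\begin{corollary}\label{lowercor}
Let $n\geq2$ be the least integer with $0\in\Delta_n(N)$. Then, for some $\epsilon>0$ and all large $R$, there is an $(n-1)$-cycle in $X^f(N,1)$ of norm at most $R$ all of whose fillings have norm at least $\exp(R^\epsilon)$.
\end{corollary}

\begin{proof}
Let $F(R)\geq R$ be a nondecreasing bound for the norms needed to fill $(n-1)$-cycles of norm at most $R$ in $X^f(N,1)$. The complex $X(N,1)$ is exact below degree $n$, by Corollary \ref{upper}. In degree $n$, its cycles of norm at most $R$ have fillings of norm $\pl F(R)$.

This complex is free over $\Z N$. Filling successively on the basis elements with $g_0=1$ gives an $N$-equivariant contraction in degrees $\le n$, with norms $\pl F(CR^C)$ on chains of norm at most $R$. The contraction descends to $X(N,L)$ for every $L$. Proposition \ref{lower} now gives $e^{cR}\pl F(CR^C)$.
\end{proof}

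\section{Proof of Theorem \ref{main}}

\subsection{A locally compact model}\label{env}

We first replace $G$ by a quasi-isometric group with the following structure. It has a closed normal subgroup $H$ that is open in a product $\prod_{v\in\Sigma}\exp\fh_v$, and $G/H$ is either $V$ or a lattice in $V$. Moreover, $G=HJ$ for a nilpotent subgroup $J$ that is connected or finitely generated.

For a triangulable group, take $H=[G,G]$ and let $J$ be a Cartan subgroup.

For a minimax group, keep the notation of \S\ref{weights}. After passing to finite index, $H^*$ has a finitely generated nilpotent supplement $J$ in $G^*$; see \cite[\S10.4]{LR}. Let $\Sigma$ consist of $\infty$ and the primes $p$ for which $G^*$ has a quasicyclic $p$-section. Push out the extension $H^*\to G^*\to G^*/H^*$ along $H^*\to\prod_{v\in\Sigma}H_v^*$, as in \cite[\S5.2]{KL}, obtaining a locally compact group $\hat G$.

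Induction along a central series shows that $G^*$ is a cocompact lattice in $\hat G$, and that $M$ is one in $\prod M_v$. Hence $G$ is quasi-isometric to $\hat G/\prod M_v$. By \cite[Lemma 4.6]{KL}, the largest radicable subgroup of $M_p$ is closed and cocompact in $M_p$. Dividing $\hat G$ by these subgroups and by $M_\infty$ gives the required group.

Since $J$ is nilpotent, after passing to finite index it preserves a decomposition of $\fh_v$ by the absolute values of its eigenvalues. This is the grading of \S\ref{weights}. On a suitable lattice in $V$, the $p$-adic weights take values in $\Z\log p$. Let $N=\prod\exp\fn_v$, and let $H_0$ be the part of $H$ of weight zero. Choose $c_1,\dots,c_r\in J$ projecting to a basis of $V$, and to a basis of $G/H$ in the discrete case. Put $s(x)=c_1^{x_1}\cdots c_r^{x_r}$ for $x\in G/H$. We write $|g|_G$ for word length, and record four estimates.

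\begin{enumerate}[(a)]
\item The quantities $|s(x)^{-1}hs(x)|$ and $|h|_x$ bound each other polynomially, up to a factor $1+|x|$. Also, $s(x)^{-1}s(y)=c\,s(y-x)$ with $c\in J\cap H$ and $|c|\pl1+|x|+|y|$.
\item $N\le H$, and $|n|_G\le C\lambda(n)$ for $n\in N$.
\item If $g=hs(x)$, then $|x|+\lambda(h)\le C(1+|g|_G)$ and $|hN|\pl1+|g|_G$.
\item $H=NH_0$, and $H/N$ is the product of a compact group and a simply connected nilpotent Lie group.
\end{enumerate}

Here (a) follows from the Jordan form and from collection in the nilpotent group $J$. For (b), note that $n$ is a product of boundedly many elements of size $\pl|n|$ from lines of nonzero weight. Each of these is conjugate to a bounded element by some $s(x)$ with $|x|\le C\lambda(n)$.

For (c), collect a word of length $R$. This writes $h$ as a product of $R$ factors, each of size at most $e^{CR}$ and of size $\pl R$ modulo $N$. At a finite place, the factors are bounded modulo $N$, because a $p$-adic matrix whose eigenvalues are units has bounded powers. A bounded subset of a unipotent $p$-adic group generates a bounded subgroup, so we also obtain (d).

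For $g=hs(x)$, put $\|g\|=|h|e^{|x|}$. Then $\|gg'\|\pl\|g\|\|g'\|$ and $\|g\|\le Ce^{C|g|_G}$. We norm $C(G)$ by giving the simplex $(g_0,\dots,g_q)$ the cost
\[
(1+|g_0|_G)\max_{i,j}\|g_i^{-1}g_j\|.
\]

\begin{lemma}\label{model}
The complexes $C(G)$ and $X^f(N,1)$ are homotopy equivalent through bounded maps and homotopies.
\end{lemma}

\begin{proof}
The Eilenberg--Zilber maps identify $X^f(N,1)$ with $C(V\times N)$, suitably normed. Map $(x,n)$ to $ns(x')$, where $x'\in G/H$ is a nearest point to $x$. Conversely, write $g=nh_0s(x)$ with $h_0\in H_0$ and $|h_0|\pl1+|g|_G$, and map $g$ to $(x,n)$. By (a)--(d), both maps are bounded. Since $h_0$ has weight zero, both composites move each vertex by an increment of polynomial cost. The prism operators supply the homotopies.
\end{proof}

We say that a quantity is \emph{polylogarithmic} in $R$ if it is $\pl\log(2+R)$.

\begin{lemma}\label{subdiv}
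There is a $G$-equivariant chain map $\psi:C(G)\to C(G)$ that fixes the vertices and has the following property. If $\sigma=(1,g_1,\dots,g_q)$ and all $\|g_i\|\le R$, then $\psi\sigma$ has mass $\pl R$, its vertices satisfy $\|g\|\pl R$, and its simplices have polylogarithmic diameter. In particular, $\psi$ is boundedly homotopic to the identity.
\end{lemma}

\begin{proof}
We construct $\psi$ by induction on the degree. It suffices to show that a cycle with the three listed properties has a filling with the same properties, for larger constants.

Send $hs(x)$ to $hN\in H/N$, and lift back to $H_0$ by a section of polynomial size. By (b), this moves the points with $\|g\|\pl R$ a distance $O(\log R)$. By (b) and (c), both the projection and the lift preserve polylogarithmic diameters on this set. So we may work in $H/N$. By (d), we may take this to be a simply connected nilpotent Lie group. There we straighten the cycle, cone it off in exponential coordinates, and subdivide. This uses polynomially many simplices within a ball of polynomial radius.

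The homotopy is obtained by coning from the first vertex, inductively on the degree.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $0\notin\Delta_n$. By Corollary \ref{upper} and Lemma \ref{model}, reduced cycles of degree $<n$ in $C(G)$ have fillings of polynomial norm. Filling inductively, we obtain an equivariant chain map in degrees $\le n$ that fixes the vertices and sends a simplex of diameter $R$ based at $1$ to a chain of norm $\pl R$. Let $\phi$ be its composite with $\psi$. Then $\phi$ replaces a simplex of diameter $R$ by polynomially many simplices of polylogarithmic diameter.

Given $d$, choose $d_1\geq d$ so large that $\phi$ maps $C^R(G)$ into $C^{\sqrt R}(G)$ for all $R\geq d_1$. Let $z\in C^d(G)$ be a reduced cycle of degree $<n$, with mass and diameter at most $m$, and let $c$ be its cone from one of its vertices. For some $k=O(\log\log m)$, the chain $\phi^kc$ lies in $C^{d_1}(G)$. Its mass is at most
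\[
m\prod_{i<k}C\bigl(d_1+m^{2^{-i}}\bigr)^C,
\]
which is polynomially bounded in $m$. Its boundary is $\phi^kz$.

On $C^{d_1}(G)$, the map $\phi$ is homotopic to the identity within some fixed $C^{d'}(G)$, and both $\phi$ and the homotopy increase mass by at most a constant factor. Hence $z-\phi^kz$ bounds a chain of mass at most $C^km$ in $C^{d'}(G)$. Thus $G$ has property $\mathrm P_n$.

Now let $n$ be the least integer with $0\in\Delta_n$. Since $\fn_v$ is generated by elements of nonzero weight, $n\geq2$. By what we have just proved, $G$ has property $\mathrm P_{n-1}$. So, for some $d$, there is an equivariant chain map $\phi$ from $C(G)$ to $C^d(G)$ in degrees $\le n-1$ that fixes the vertices. It sends a simplex of diameter $R$ to a chain of mass and diameter $\pl R$. For the diameter bound, we discard the connected components of a filling that do not meet its boundary.

Corollary \ref{lowercor} and Lemma \ref{model} provide $(n-1)$-cycles $z\in C(G)$ of norm at most $R$ whose fillings have norm at least $\exp(R^\epsilon)$. The cycle $z'=\phi\psi z$ lies in $C^d(G)$ and has mass and diameter $\pl R$. The simplices of $\psi z$ have polylogarithmic diameter, and hence so do those of a homotopy from $\psi z$ to $z'$. Therefore $z-z'$ bounds a chain whose norm is at most the exponential of a polylogarithmic function of $R$.

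Suppose that $z'$ has a filling of mass $K$ in $C^{d'}(G)$. After superfluous components are discarded, this filling has norm $\pl KR$, with constants depending on $d'$. It follows that $K\geq\exp(R^{\epsilon/2})$ for large $R$. This proves (ii), and with it the remaining implication in (i).
\end{proof}

\section{Examples}

We begin with a family for which only the terms with $j=1$ matter.

\begin{example}\label{affine}
Let $G=N\rtimes A$, where $N$ is a maximal unipotent subgroup of a split semisimple real group and $A$ is a connected subgroup of the split torus on which no simple root vanishes. Then $W_1$ consists of the restrictions of the simple roots. By Kostant's theorem \cite{Kostant}, each weight in $W_j$ is a positive combination of at most $j$ of them. Hence $G$ has $\mathrm P_n$ if and only if no $n$ simple roots, restricted to $A$, have $0$ in their convex hull.

For instance, if $d\geq2$, then $\R^d\rtimes\mathrm{SL}_d(\R)$ has a cocompact subgroup of this form. Its $d$ simple roots satisfy a single relation, all of whose coefficients are positive. So this group has polynomial fillings up to dimension $d-1$, while $\FV^d$ is at least $\exp(m^\epsilon)$.
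\end{example}

The next example shows that the direct analogues of Abels's two obstructions are not sufficient in dimension three.

\begin{example}\label{mixed}
Let $N_1$ be the group of real unitriangular $4\times4$ matrices modulo its center. Let $V=\R^3$ act so that the simple roots $\alpha_1,\alpha_2,\alpha_3$ form a basis of $V^*$, and put $\theta=\alpha_1+\alpha_2+\alpha_3$. The unitriangular group is a nonsplit central extension of $N_1$, so $\theta\in W_2(N_1)$. Let $G=(N_1\times\R)\rtimes V$, where the factor $\R$ has weight $-2\theta$.

No three elements of $W_1=\{\alpha_1,\alpha_2,\alpha_3,-2\theta\}$ have $0$ in their convex hull. Also, $0\notin W_j$ for $j\le3$: the weights of $N_1$ have height at most two, whereas $2\theta$ has height six. Nevertheless, $0$ lies on the segment joining $\theta\in W_2$ to $-2\theta\in W_1$. Thus $G$ has $\mathrm P_2$ but not $\mathrm P_3$.
\end{example}

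Our last example shows that a minimax group and its torsion-free cover can behave very differently.

\begin{example}
Let $d,s\geq2$, and let $l$ be a product of $s-1$ distinct primes. Let $A$ be Abels's group of invertible upper triangular $(d+1)\times(d+1)$ matrices over $\Z[1/l]$ whose diagonal entries are positive and whose first and last diagonal entries equal $1$. The set $W_1$ consists of the weights $\alpha_{iv}$, where $i$ runs over the $d$ simple roots and $v$ over the $s$ places.

All relations among these weights follow from $\sum_i\alpha_{iv}=0$ and $\sum_v\alpha_{iv}=0$. Thus the coefficient matrix of a relation has the form $(a_i+b_v)$. If such a matrix is nonnegative and nonzero, then the row or the column of a largest entry is entirely positive. Using Kostant's theorem again, we conclude that $A$ has $\mathrm P_n$ if and only if $n<\min\{d,s\}$.

Now divide $A$ by the central subgroup $\Z$ in its upper right corner. The quotient has quasicyclic subgroups, and its Lie algebra $\fn_\infty$ is the strictly upper triangular algebra modulo its center. That center has weight zero, so $0\in W_2$. Hence the quotient fails $\mathrm P_2$, although its cover $A$ has $\mathrm P_n$ for $n$ as large as we please when $d$ and $s$ are large.
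\end{example}

\end{document}
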